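\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title{Destabilising toric Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
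We determine the linear stability, as fixed points of the Ricci flow, of all closed Einstein four-manifolds with positive scalar curvature and a two-torus of isometries. Apart from the round $\mathbb{S}^{4}$ and $\mathbb{RP}^{4}$ and the Fubini--Study $\mathbb{CP}^{2}$, every one of them is unstable. This proves Hamilton's stability conjecture for toric Einstein metrics. Each unstable simply connected example has exactly $b_{2}-1$ invariant destabilising directions. The proof uses perturbations that couple an inflation of the torus orbits to a deformation of the orbit space.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
An Einstein metric of positive scalar curvature shrinks homothetically under the Ricci flow. It is expected to model generic singularities only if it is stable. Cao, Hamilton and Ilmanen \cite{CHI} turned stability into a spectral problem by computing the second variation of Perelman's $\nu$-entropy. In particular, a metric with $\Ric(g)=\lambda g$ is \emph{linearly unstable} if there is a non-zero divergence-free, trace-free (TT) tensor $h$ with
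\begin{equation}\label{unstable}
\Delta_{L}h=-\mu h,\qquad \mu<2\lambda ,
\end{equation}
where $\Delta_{L}$ is the Lichnerowicz Laplacian. A conjecture of Hamilton predicts that, up to quotients, the standard $\mathbb{S}^{4}$ and $\mathbb{CP}^{2}$ are the only linearly stable positive Einstein four-manifolds, and even the only linearly stable compact shrinking solitons in this dimension (see \cite{Cao} and \cite[Section 2.2]{BHM}).

Until recently, every known simply connected example other than the sphere was conformally K\"ahler, and complex geometry could be used to test the conjecture. Ozuch \cite{Oz}, Li and Sun \cite{LS}, and Broder and Lafuente \cite{BL} have now constructed infinitely many examples that are not of this type. These metrics are \emph{toric}, meaning that they admit an effective isometric action of a two-torus. They are plentiful: by \cite{LS}, a closed simply connected four-manifold with an effective two-torus action carries a toric Einstein metric exactly when its Euler characteristic is at least three times the absolute value of its signature. We prove the conjecture for all toric Einstein metrics.

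\begin{theorem}\label{thmA}
Let $(M^{4},g)$ be a closed, connected, toric Einstein manifold with positive scalar curvature. Then $(M,g)$ is linearly unstable, unless it is homothetic to the round $\mathbb{S}^{4}$, the round $\mathbb{RP}^{4}$, or $\mathbb{CP}^{2}$ with the Fubini--Study metric.
\end{theorem}

On the three exceptions the second variation of $\nu$ is non-positive \cite{CHI}, \cite{CH}, so the list is optimal. We do not address metrics with less symmetry, or solitons that are not Einstein.

Theorem \ref{thmA} comes from an exact count. When $M$ is simply connected, its orbit space $\Sigma$ is a polygon with $b_{2}(M)+2$ vertices. The infinitesimal deformations of the conformal structure of this polygon form a space $\cQ$ of dimension $b_{2}(M)-1$, defined in Section \ref{sec:2}. Every such deformation is induced by a destabilising tensor.

\begin{theorem}\label{thmB}
Let $(M^{4},g)$ be a closed, simply connected, toric Einstein manifold with positive scalar curvature and $b_{2}(M)\geq2$. Let $\cU$ be the span of the torus-invariant TT tensors satisfying \eqref{unstable}. Then
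$$\dim\cU=b_{2}(M)-1 .$$
Moreover, the map $\Pi:\cU\rightarrow\cQ$ recording the induced change in the conformal structure of $\Sigma$ is an isomorphism.
\end{theorem}

For example, every toric Einstein metric on the connected sum of $n\geq1$ copies of $\mathbb{S}^{2}\times\mathbb{S}^{2}$ has $2n-1$ invariant destabilising directions. Combining Theorem \ref{thmA} with work of Kr\"oncke \cite{Kr} also settles the nonlinear problem.

\begin{cor}\label{corC}
A closed toric Einstein four-manifold with positive scalar curvature is dynamically stable under the normalised Ricci flow if and only if it has constant curvature.
\end{cor}

\subsection{The Yamabe invariant}
Stability also bears on whether an Einstein metric realises the Yamabe invariant of its manifold, that is, the supremum of the Yamabe constants of all conformal classes.

\begin{cor}\label{corD}
Let $(M,g)$ be as in Theorem \ref{thmA}, and not one of the three exceptions. Then the Yamabe constant of $[g]$ is strictly smaller than the Yamabe invariant of $M$.
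\end{cor}

\subsection{Relation to other works on stability}
K\"ahler--Einstein metrics with $h^{1,1}>1$ are destabilised by harmonic forms \cite{CHI}. The Page and Chen--LeBrun--Weber metrics were studied in \cite{Young}, \cite{HHS} and \cite{HM}, and Biquard and Ozuch \cite{BO} proved instability in the conformally K\"ahler, non-K\"ahler case. These results cover four simply connected toric metrics. The closest earlier result is \cite[Proposition 6.3]{Oz}, in which Ozuch shows that his metrics on connected sums of $\mathbb{S}^{2}\times\mathbb{S}^{2}$ are unstable. His proof uses an orientation-reversing isometry preserving every orbit, so it does not apply to a general torus action, or to any manifold of non-zero signature. For non-compact Ricci-flat metrics with symmetry, see \cite{Oz2}.

A related approach is the method of Batat, Hall and Murphy \cite{BHM} for warped products, which builds on the ballooning modes of Gibbons, Hartnoll and Pope \cite{GHP}. They perturb the base and the size of the fibre, leave the shape of the fibre alone, and use the equations satisfied by the warping function to find the sign of the stability integral. We use the same class of tensors, with the area of the orbits in the role of the warping function. The main new ingredients are Propositions \ref{mainprop} and \ref{dense}.

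Some auxiliary steps have precedents. Lemma \ref{curv} is proved for diagonal metrics by Chen and Dong \cite{CD}, and maximum principles of this kind for the Weyl curvature are central to \cite{LS}. We include a proof but claim no novelty for it. The upper bound in Theorem \ref{thmB} combines the Lichnerowicz--Obata inequality with the negative curvature of the hyperbolic plane, as does the linear analysis in \cite{Oz}. The case $b_{2}\leq1$ of Theorem \ref{thmA} rests on a uniqueness theorem of Li and Sun, quoted as Theorem \ref{LSthm}. Theorem \ref{thmB} is independent of it.

\subsection{Conventions}
We normalise $\Ric(g)=3g$. Laplacians have non-positive spectrum, and $\Delta_{L}h=\Delta_{M}h+2\Riem(h,\cdot)-6h$. Operators carrying the letter $M$ belong to $(M,g)$. The undecorated $\nabla$, $\div$ and $\Delta$ belong to the orbit space $(\Sigma,g_{\Sigma})$, whose Gauss curvature is $K$ and whose area form is $dA$.

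Using a local oriented orthonormal frame on $\Sigma$, we write a vector or covector $Y$ as $Y_{1}+iY_{2}$, and a trace-free symmetric tensor $\beta$ as $\beta_{11}+i\beta_{12}$. The symbol $|\beta|$ means the modulus of this number. Put $\partial=\nabla_{1}-i\nabla_{2}$ and $\db=\nabla_{1}+i\nabla_{2}$. Then, for a real function $r$,
$$dr=\db r,\qquad \beta(Y)=\beta\bar{Y},\qquad \div Y=\Re\partial Y,\qquad \div\beta=\partial\beta .$$

\section{Background}\label{sec:2}
\subsection{Toric Einstein metrics}
Until the proof of Theorem \ref{thmA}, the manifold $M$ is simply connected. Write $T=\mathbb{R}^{2}/\mathbb{Z}^{2}$. By Orlik and Raymond \cite{OR}, $\Sigma=M/T$ is a closed disc whose boundary has
$$k=\chi(M)=b_{2}(M)+2$$
vertices, which are the fixed points. The action is free over the interior $\Sigma^{\circ}$. Each open edge has a circle as its isotropy group, and adjacent edges have different circles. If $k=2$ or $k=3$, then $M$ is diffeomorphic to $\mathbb{S}^{4}$ or $\mathbb{CP}^{2}$ respectively.

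\begin{theorem}[Li--Sun \cite{LS}]\label{LSthm}
Up to scaling and isometry, the only toric Einstein metrics on $\mathbb{S}^{4}$ and $\mathbb{CP}^{2}$ are the round metric and the Fubini--Study metric.
\end{theorem}

\emph{From now on we assume $k\geq4$.} The following description is standard; see \cite{CD}, \cite{LS} and \cite{Oz}. The Einstein equation forces the twist scalars of the action to be constant, and they vanish at a fixed point. So on the principal part $M^{\circ}=\Sigma^{\circ}\times T$ we have
$$g=g_{\Sigma}\oplus G,\qquad G=G_{ab}\,d\phi^{a}d\phi^{b}.$$
Set
$$\rho=\sqrt{\det G},\qquad u=\log\rho,\qquad m=|du|^{2},\qquad \Phi=G/\rho,\qquad j=\Phi^{-1}d\Phi .$$
Invariant functions are integrated over $M$ using $dV=\rho\,dA$. The map $\Phi$ takes values in the hyperbolic plane, with the metric $g_{\mathbb{H}}=\frac12\tr(j\otimes j)$ of curvature $-1$. Any metric of this form has
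\begin{equation}\label{scal}
\scal=2K-2\rho^{-1}\Delta\rho+\tfrac12\left(m-|d\Phi|^{2}\right),
\end{equation}
and the Einstein equations are
\begin{equation}\label{Ein}
\begin{gathered}
\Delta\rho=-6\rho,\qquad \div(\rho j)=0,\qquad 4K=|d\Phi|^{2}-m,\\
\left(\nabla^{2}u+\tfrac12du\otimes du+\tfrac12\Phi^{*}g_{\mathbb{H}}\right)_{0}=0,
\end{gathered}
\end{equation}
where the subscript denotes the trace-free part.

The map $\iota:\phi\mapsto-\phi$ extends to an isometry of $M$. It fixes a closed totally geodesic surface $\widehat\Sigma$ made of four copies of $\Sigma$, which are permuted by the two-torsion subgroup of $T$. Thus $\Sigma$ has geodesic edges and right angles. A tensor on $\Sigma$ is called \emph{smooth} if it comes from a smooth tensor on $\widehat\Sigma$ invariant under this subgroup. By the slice theorem and Whitney's theorem on even functions, smooth functions and vector fields on $\Sigma$ lift to smooth invariant functions and horizontal fields on $M$.

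In suitable normal coordinates $(x,y)$, the function $\rho$ is a smooth positive multiple of $x$ near an edge, and of $xy$ near a vertex. Hence $m\rightarrow\infty$ at $\partial\Sigma$. Also $du\wedge dm\not\equiv0$, since the leading terms of $u$ and $m$ at a vertex are $\log xy$ and $x^{-2}+y^{-2}$.

Let $\cH$ be the space of smooth symmetric $2$-tensors on $M$ invariant under $T$ and $\iota$. Each $h\in\cH$ can be written uniquely as
\begin{equation}\label{comp}
h=rg+2\sigma g_{\Sigma}+2\beta+G\tau .
\end{equation}
Here $r$ and $\sigma$ are smooth functions, $\beta$ is a smooth trace-free tensor on $\Sigma$, and $\tau$ is a trace-free matrix-valued function on $\Sigma^{\circ}$ with $G\tau$ symmetric. For a smooth vector field $\xi$ on $\Sigma$, the Lie derivative $L_{\xi}g$ lies in $\cH$ and has
$$\beta_{\xi}=\tfrac12\db\xi,\qquad r_{\xi}=\xi(u).$$
By averaging, every Lie derivative of $g$ lying in $\cH$ is of this form.

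Let $\cQ$ be the space of smooth trace-free, divergence-free tensors on $\Sigma$. For $h\in\cH$, define $\Pi(h)$ to be the $L^{2}(dA)$-orthogonal projection of $\beta$ onto $\cQ$.

\begin{lemma}\label{moduli}
The space $\cQ$ has dimension $k-3$. We have $\Pi(h)=0$ if and only if $\beta=\beta_{\xi}$ for a smooth $\xi$. Every element of $\cQ$ equals $\Pi(2\beta)$ for some $\beta$ compactly supported in $\Sigma^{\circ}$. Finally, $\Pi$ is continuous in the norm of $H^{1}(M)$.
\end{lemma}
\begin{proof}
Map $\Sigma$ conformally onto the closed unit disc. At a vertex, a conformal coordinate on the disc is the square of one on $\widehat\Sigma$. So $\cQ$ consists of the real parts of the meromorphic quadratic differentials on the sphere that are real along $\mathbb{S}^{1}$ and have at worst simple poles, located at the vertices $z_{1},\dots,z_{k}$. Taking residues gives
\begin{equation}\label{res}
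\cQ^{*}\cong\Big(\bigoplus_{a=1}^{k}T_{z_{a}}\mathbb{S}^{1}\Big)\Big/\mathfrak{m},\qquad \mathfrak{m}=\mathrm{span}\{\partial_{\theta},\ \cos\theta\,\partial_{\theta},\ \sin\theta\,\partial_{\theta}\},
\end{equation}
and the first claim follows. The second is the Fredholm alternative for the elliptic operator $\xi\mapsto\beta_{\xi}$ on $\widehat\Sigma$. The third holds because no non-zero element of $\cQ$ is orthogonal to all compactly supported $\beta$. For the last, $\int|h|\,dA\leq\|h\|_{L^{4}(M)}\|\rho^{-1}\|_{L^{4/3}(M)}$, the second factor is finite, and $H^{1}(M)\subset L^{4}(M)$.
\end{proof}

\subsection{Linear stability for Ricci flow}
The metric $g$ is a critical point of $\mathcal{S}(g)=\int_{M}(\scal-6)\,dV$. We call
$$I(h)=\frac12\frac{d^{2}}{ds^{2}}\mathcal{S}(g+sh)\Big|_{s=0}$$
the \emph{stability integral}, and write $I(\cdot,\cdot)$ for its polarisation. It is continuous on $H^{1}(M)$, and it can be computed along any path of metrics with velocity $h$.

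We use the following facts from \cite[Chapter 4]{Bes}. As $g$ is not round, every smooth symmetric tensor is uniquely a sum of a TT tensor, a constant multiple of $g$, a tensor $cg$ with $\int c\,dV=0$, and a Lie derivative of $g$. The four summands are $I$-orthogonal, and $I(L_{\xi}g,\cdot)=0$. For a TT tensor $h$ and any function $c$,
\begin{equation}\label{Istd}
I(h,\cdot)=\frac14\int\langle\Delta_{L}h+6h,\cdot\rangle\,dV,\qquad I(cg)=\frac32\int\left(|dc|^{2}-4c^{2}\right)dV .
\end{equation}
Thus \eqref{unstable} has a solution exactly when $I$ is positive on some TT tensor. By the Lichnerowicz--Obata theorem, $I(cg)$ is bounded below by a positive multiple of $\|c\|_{H^{1}}^{2}$ when $c$ has mean zero.

\begin{lemma}\label{local}
Let $h$ be a finite sum of TT eigentensors of $\Delta_{L}$. If $h=L_{\xi}g$ on some non-empty open subset of $M$, then $h=0$.
\end{lemma}
\begin{proof}
This is Nomizu's continuation argument \cite{No}. Both $g$ and $h$ are real-analytic. If $\omega$ is the skew part of $\nabla^{M}\xi$, then $\nabla^{M}\xi=\frac12h+\omega$, and the Ricci identity expresses $\nabla^{M}\omega$ linearly in terms of $\xi$ and $\nabla^{M}h$. So $(\xi,\omega,1)$ is a local parallel section of a real-analytic connection on $TM\oplus\Lambda^{2}\oplus\mathbb{R}$. Such a section continues along every path, and so extends to the simply connected manifold $M$. Then $h$ is globally a Lie derivative as well as TT, and it vanishes.
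\end{proof}

\subsection{A heuristic for destabilising toric metrics}
This subsection is motivation only. The orbit space of $\mathbb{S}^{2}\times\mathbb{S}^{2}$ is a square, and the usual destabilising tensor, which inflates one factor and deflates the other, turns it into a rectangle. This suggests looking for one instability for each conformal modulus of $\Sigma$.

For warped products, \cite{BHM} uses explicit divergence-free tensors of the form \eqref{comp} with $\tau=0$. Our tensors also have $\tau=0$ but satisfy a different gauge condition, which determines $\beta$ from the inflation factor $r$. In this gauge, and for the best choice of $\sigma$, the stability integral is bounded below by a sum of squares. That alone does not prove instability, because $I$ is also positive on conformal variations. We therefore show that the gauge can always be reached approximately, and then remove the conformal variations by a minimax argument. What is left has dimension $k-3$.

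\section{Geometric operators for toric metrics}\label{sec:3}
Write $U=du$. Regard $\Phi^{*}T\mathbb{H}$ as a Hermitian line bundle, and put
$$P=\partial\Phi,\qquad N=\db\Phi,\qquad J=\tfrac14\left(|P|^{2}-|N|^{2}\right).$$
Then $J$ is the Jacobian of $\Phi$, and $2|d\Phi|^{2}=|P|^{2}+|N|^{2}$. Equations \eqref{Ein} give
\begin{equation}\label{EinC}
\begin{gathered}
\partial U=-(m+6),\qquad \db U=-\tfrac12\left(U^{2}+N\bar{P}\right),\\
\db P=\partial N=-\tfrac12\left(UP+\bar{U}N\right).
\end{gathered}
\end{equation}

\begin{lemma}[Curvature bound]\label{curv}
We have $|P|^{2}\leq m+4$ and $|N|^{2}\leq m+4$ on $\Sigma^{\circ}$, and $K<1$ on all of $\Sigma$. The function $u$ has exactly one critical point $o$, which is a non-degenerate maximum.
\end{lemma}
\begin{proof}
Let $w=\frac14(|P|^{2}-m-4)=K-1+\frac12J$. The normal curvature of $\widehat\Sigma$ is the commutator of the shape operators of the orbits, and equals $\frac12J$ for one orientation of $M$. So $w$ is smooth on $\widehat\Sigma$, and hence on $M$.

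Put $q=\partial P+\bar{U}P$. The Ricci identity is $(\db\partial-\partial\db)P=2(K+J)P$, where $2(K+J)=\frac34|P|^{2}-\frac14|N|^{2}-\frac12m$. With \eqref{EinC}, we obtain
$$4\,\partial w=\bar{P}q-6w\bar{U},\qquad \db q=-\tfrac12Uq+3wP .$$
Applying $\db$ to the first equation gives
$$4\Delta w=|q|^{2}-\tfrac32U\bar{P}q+3w|P|^{2}-6\bar{U}\db w+6(m+6)w .$$
Eliminating $\bar{P}q$ and $|P|^{2}$, we find
$$\Delta w+3\langle du,dw\rangle=3w(w+4)+\tfrac14|q|^{2}.$$
The horizontal and vertical traces of the Hessian of $w$ on $M$ are $\Delta w$ and $\langle du,dw\rangle$. Hence $\langle a,\mathrm{Hess}_{M}w\rangle\geq3w(w+4)$ on $M^{\circ}$, for a tensor $a$ with $g\leq a\leq3g$. Choosing limiting values of $a$ extends this inequality to every point of $M$. Evaluating at a maximum shows that $w\leq0$. Hopf's strong maximum principle needs no continuity of the coefficients, and shows that either $w<0$ everywhere or $w\equiv0$.

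Reversing the orientation of $\mathbb{H}$ gives the same result for $w'=\frac14(|N|^{2}-m-4)$. Now $w+w'=2(K-1)$, while $\int K\,dA=2\pi-k\pi/2\leq0$ by Gauss--Bonnet. So $w$ and $w'$ do not both vanish identically, and $K<1$.

At a critical point of $u$ we have $\Delta u=-6$ and $|\db U|\leq2$, so the Hessian is negative definite. As $u\rightarrow-\infty$ at the boundary of the connected surface $\Sigma$, there is exactly one critical point.
\end{proof}

On $\Sigma^{*}=\Sigma^{\circ}\setminus\{o\}$ define the functions
$$f=1+\frac4m,\qquad \kappa=\frac{N\bar{P}}{fU^{2}},\qquad \gamma=1-\kappa,\qquad \Theta=\Big(1-\frac{|P|^{2}}{fm}\Big)\Big(1-\frac{|N|^{2}}{fm}\Big).$$
Then $|d\Phi|^{2}=\frac12fm(1+|\kappa|^{2}-\Theta)$. Lemma \ref{curv} and the inequality $2|P||N|\leq|P|^{2}+|N|^{2}$ give
\begin{equation}\label{bounds}
\begin{gathered}
1-|\kappa|\geq\frac{4(1-K)}{m+4}>0,\qquad 0\leq\Theta\leq(1-|\kappa|)^{2},\\
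\Re\gamma^{-1}\geq\frac{1}{1+|\kappa|}>\frac12 .
\end{gathered}
\end{equation}

\begin{lemma}[First derivatives]\label{deriv}
Let $D=\bar{U}^{-1}\partial$ and $v=u+\frac12\log(m+4)$. Then
\begin{gather*}
\db U=-\tfrac12U^{2}(1+f\kappa),\qquad Dm=-\tfrac12fm(3+\bar\kappa),\qquad mDf=2f(3+\bar\kappa),\\
D\kappa=\tfrac12f\kappa(3-\bar\kappa)-\tfrac12(1+\kappa-\Theta),\qquad 4\,dv=\gamma U,\qquad \partial(\gamma U)=-\Omega,
\end{gather*}
where $\Omega=4+\frac12fm(1-|\kappa|^{2})+\frac12m\Theta$.
\end{lemma}
\begin{proof}
The first three identities and the formula for $dv$ follow directly from \eqref{EinC}, as does $\partial(N\bar{P})=-\bar{U}N\bar{P}-U|d\Phi|^{2}$. The latter gives
$$D(f\kappa)=f\kappa(3f-2)-\tfrac12f(1+|\kappa|^{2}-\Theta).$$
Subtracting $\kappa Df$ and dividing by $f$ yields $D\kappa$. Finally, $\partial(\gamma U)=-(m+6)\gamma-mD\kappa$.
\end{proof}

\begin{lemma}[Hardy inequality]\label{Hardy}
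Let $V$ be a neighbourhood of $o$. There is a constant $C_{V}$ such that $\int_{\Sigma\setminus V}r^{2}|\gamma U|^{-2}\,dV\leq C_{V}\|r\|_{H^{1}(M)}^{2}$ for all invariant functions $r$.
\end{lemma}
\begin{proof}
We have $|\gamma U|=4|dv|$, which does not vanish on $\Sigma^{*}$. The function $e^{2v}=|d\rho|^{2}+4\rho^{2}$ is smooth on $\Sigma$. It is positive except at the vertices, where it has non-degenerate zeros, so $|dv|\rightarrow\infty$ there.

Consider a critical point of $v$ on an edge. The second derivative of $v$ in the normal direction is the limit, along the normal, of
$$\langle du,dv\rangle=\tfrac14m\Re\gamma\geq(1-K)/f ,$$
so it is positive. Since $\Delta v=-\Omega/4\leq-1$, the point is a non-degenerate saddle. There are therefore finitely many such points, and outside $V$ the function $|dv|$ is bounded below by a positive multiple of the distance to them. They correspond to circles in $M$, and the claim follows from Hardy's inequality in codimension three.
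\end{proof}

We next compute the stability integral. For a pair $(\beta,r)$, put
\begin{align*}
E&=\div\big(dr-2\beta(du)\big)+2\langle du,dr-\beta(du)\rangle,\\
\mathcal{L}&=\tfrac1{12}E^{2}-2\langle dr-\beta(du),\div\beta\rangle+(6-4K)|\beta|^{2}\\
&\qquad+\tfrac12|dr|^{2}+r\langle du,dr\rangle-3r^{2},
\end{align*}
and $\cJ(\beta,r)=\int\mathcal{L}\,dV$. Since $\Delta r$ and $\langle du,dr\rangle$ are partial traces of $\mathrm{Hess}_{M}r$, the functional $\cJ$ is continuous in $r\in H^{2}(M)$ for each compactly supported $\beta$.

\begin{lemma}[Stability integral]\label{second}
Let $h$ be as in \eqref{comp}, with $r\in H^{2}(M)$ and with $\sigma,\beta,\tau$ smooth and compactly supported in $\Sigma^{\circ}$. Then
$$I(h)=\cJ(\beta,r)-12\int\Big(\sigma+\frac r2+\frac E{12}\Big)^{2}dV-\frac14\int|d\tau|^{2}dV-\frac12\ell(\tau),$$
where $\ell(\tau)=\int\tr\langle rj-2\beta(j),d\tau\rangle\,dV$ and matrix norms are taken with respect to $G$.
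\end{lemma}
\begin{proof}
By continuity we may take $r$ smooth. Suppose first that $r$ is compactly supported. Put $\varsigma=\sigma+r/2$ and use the path
$$g_{s}=e^{2s\varsigma}g_{\Sigma}e^{2s\beta}\oplus(1+sr)Ge^{s\tau}.$$
Let $K_{s}$ and $\langle\cdot,\cdot\rangle_{s}$ refer to $g_{\Sigma}e^{2s\beta}$, which has area form $dA$. By \eqref{scal}, up to a constant $\mathcal{S}(g_{s})$ equals
$$\int\Big(2\rho_{s}K_{s}+2s\langle d\rho_{s},d\varsigma\rangle_{s}+\frac{|d\rho_{s}|_{s}^{2}}{2\rho_{s}}-\frac{\rho_{s}}2|d\Phi_{s}|_{s}^{2}-6\rho_{s}e^{2s\varsigma}\Big)dA,$$
with $\rho_{s}=(1+sr)\rho$ and $\Phi_{s}=\Phi e^{s\tau}$. For an orthonormal frame on a surface, $K=-\div\sum_{a}(\div e_{a})e_{a}$. Applied to the frame $e^{-s\beta}e_{a}$, this gives
$$K_{s}=K+s\div\div\beta-s^{2}\div\left(\tfrac12d|\beta|^{2}+\beta(\div\beta)\right)+O(s^{3}).$$
When $\tau=0$, the coefficient of $s^{2}$ is therefore the integral against $dV$ of
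\begin{align*}
&2r\div\div\beta-r\beta(du,du)+r\beta(d\Phi,d\Phi)\\
&+2\langle dr+r\,du,d\varsigma\rangle-4\beta(du,d\varsigma)-12r\varsigma-12\varsigma^{2}\\
&+\langle du,d|\beta|^{2}\rangle+2\langle\beta(du),\div\beta\rangle-4K|\beta|^{2}+\tfrac12|dr|^{2}-2\beta(du,dr).
\end{align*}
Integrate by parts and use \eqref{Ein}. The first line becomes $-2\langle dr,\div\beta\rangle+2\beta(du,dr)$, the second becomes $-2\varsigma E-12\varsigma^{2}$, and $\langle du,d|\beta|^{2}\rangle$ becomes $6|\beta|^{2}$. The last two terms of $\mathcal{L}$ have total integral zero, so the formula holds when $\tau=0$.

In general $\Phi_{s}^{-1}d\Phi_{s}$ is conjugate to $j+s\,d\tau+\frac12s^{2}[\tau,d\tau]+O(s^{3})$, and the $G$-adjoint of $d\tau$ is $d\tau+[j,\tau]$. Hence
$$\tfrac12|d\Phi_{s}|^{2}_{s}=\tfrac12|d\Phi|_{s}^{2}+\tfrac s2\tr\langle j,d\tau\rangle_{s}+\tfrac{s^{2}}4|d\tau|^{2}+O(s^{3}),$$
which gives the terms involving $\tau$.

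Now let $r$ be any smooth invariant function. Both sides of the formula are integrals of local quadratic expressions, so their polarisations agree whenever one argument is compactly supported in $M^{\circ}$. It remains to check $h=rg$. Here $E=\Delta_{M}r+\langle du,dr\rangle$, and the right-hand side is $\int(\frac32|dr|^{2}-6r^{2})\,dV$, in agreement with \eqref{Istd}.
\end{proof}

Let $\cN\subset\cH$ consist of the tensors with $\beta=0$ and $r$ constant. Let $\cN_{c}\subset\cN$ consist of those for which $\sigma$ and $\tau$ are compactly supported in $\Sigma^{\circ}$.

\begin{lemma}[Stable directions]\label{neg}
For $n\in\cN$,
$$I(n)\leq-\int\left(3r^{2}+3(r+2\sigma)^{2}+\tfrac14|d\tau|^{2}\right)dV .$$
Suppose that $n\in\cN$, or that $n$ is smooth, $T$-invariant and odd under $\iota$. If $I(n)\geq0$, then $n$ is locally a Lie derivative of $g$ on $M^{\circ}$.
\end{lemma}
\begin{proof}
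On $\cN_{c}$ the formula holds with equality, by Lemma \ref{second} and $\div(\rho j)=0$. As $M\setminus M^{\circ}$ has codimension two, there are invariant cut-off functions $\chi_{l}\in C_{c}^{\infty}(M^{\circ})$, equal to one on an exhausting sequence of compact sets, with $\|d\chi_{l}\|_{L^{2}}\rightarrow0$. Then $rg+\chi_{l}(n-rg)\rightarrow n$ in $H^{1}$, and Fatou's lemma gives the inequality. If $I(n)\geq0$, then $n=G\tau$ with $\tau$ constant. This is the Lie derivative of $g$ along the local field $\frac12\tau^{a}_{b}\phi^{b}\partial_{\phi^{a}}$.

An odd tensor is the velocity of a path $g_{\Sigma}+G_{ab}(d\phi^{a}+s\alpha^{a})(d\phi^{b}+s\alpha^{b})$, where the $\alpha^{a}$ are one-forms on $\Sigma^{\circ}$. The volume form is constant along this path, and the scalar curvature is $12-\frac12s^{2}G_{ab}\langle d\alpha^{a},d\alpha^{b}\rangle$. The same cut-off argument shows that $I(n)\geq0$ forces $d\alpha^{a}=0$. The path is then locally a change of the coordinates $\phi^{a}$.
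\end{proof}

The last lemma of this section uses the method of Cordes \cite{Co}.

\begin{lemma}[Regularity]\label{reg}
Let $r\in H^{1}(M)$ be invariant. If the distribution $\mathcal{E}r=\Delta r+2\langle du,dr\rangle$ on $\Sigma^{\circ}$ lies in $L^{2}(dV)$, then $r\in H^{2}(M)$.
\end{lemma}
\begin{proof}
For invariant $c\in H^{2}(M)$ we have $\mathcal{E}c-\frac32\Delta_{M}c=\frac12\langle G-g_{\Sigma},\mathrm{Hess}_{M}c\rangle$. By Bochner's formula,
$$\|\mathcal{E}c-\tfrac32\Delta_{M}c\|_{L^{2}}\leq\|\mathrm{Hess}_{M}c\|_{L^{2}}\leq\|\Delta_{M}c\|_{L^{2}}\leq\tfrac23\|(\tfrac32\Delta_{M}-1)c\|_{L^{2}}.$$
So $\mathcal{E}-1:H^{2}\rightarrow L^{2}$ is invertible on invariant functions. Choose $c\in H^{2}$ with $(\mathcal{E}-1)c=(\mathcal{E}-1)r$. Then $b=r-c$ lies in $H^{1}(M)$ and solves $\div(\rho^{2}db)=\rho^{2}b$ on $\Sigma^{\circ}$. Let $\chi$ be a cut-off function that vanishes for $\rho\leq\epsilon$, equals one for $\rho\geq2\epsilon$, and has $\rho|d\chi|$ bounded independently of $\epsilon$. Testing the equation with $\chi b$ gives
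$$\int\chi\rho^{2}\left(|db|^{2}+b^{2}\right)dA\leq\mathrm{const}\cdot\int_{\{\rho\leq2\epsilon\}}|b||db|\,dV .$$
The right-hand side tends to zero with $\epsilon$, so $b=0$.
\end{proof}

\section{The balanced variations}\label{sec:4}
\begin{definition}[Balanced variations]
A pair $(\beta,r)$ is \emph{admissible} if $\beta$ is smooth and compactly supported in $\Sigma^{\circ}$, and $r\in H^{2}(M)$ is invariant, smooth near $o$, and satisfies $r(o)=0$ and $dr(o)=0$. Its \emph{defect} is the vector field
$$A(\beta,r)=dr-\bar\gamma\bar{U}\beta-\frac{4\kappa r}{\gamma\bar{U}}$$
on $\Sigma^{*}$. The pair is \emph{balanced} if its defect vanishes.
\end{definition}

For an admissible pair we also put
$$B=\frac{\beta\bar{U}}{U},\qquad X=\frac{dr}{U}-B,\qquad F=E+12\Re X+6fr .$$
Near $o$, the function $|U|$ is comparable to the distance from $o$. So $B$, $X$, $fr$ and $f|A|^{2}$ are bounded there. With Lemma \ref{Hardy}, this shows that $A\in L^{2}(f\,dV)$.

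\begin{proposition}\label{mainprop}
There is a positive continuous function $C$ on $\Sigma^{*}$ such that every admissible pair satisfies
$$\cJ(\beta,r)\geq\int\Big(\frac1{12}F^{2}+Cr^{2}-\frac12f|A|^{2}\Big)dV .$$
\end{proposition}
\begin{proof}
We may assume that $r$ is smooth. Indeed, $r$ is the $H^{2}$-limit of smooth invariant functions that agree with it near $o$, and the inequality passes to the limit by Lemma \ref{Hardy} and Fatou's lemma.

\emph{Step 1: a pointwise identity.} Put $\psi=\gamma+2/\gamma$ and $\zeta=2+f\psi$, and consider the vector fields
$$Z_{1}=UX^{2},\qquad Z_{2}=frU(X-B),\qquad Z_{3}=r^{2}\zeta/\bar{U}.$$
We will find a function $C$ for which
\begin{equation}\label{ident}
\mathcal{L}+\div_{M}(Z_{1}+Z_{2}+Z_{3})=\frac1{12}F^{2}+\frac12fm\Theta|B|^{2}+Cr^{2}-\frac12f|A|^{2},
\end{equation}
where $\div_{M}Z=\Re(\partial Z+\bar{U}Z)$. We have
$$dr=U(X+B),\qquad dr-\beta(du)=UX,\qquad dr-2\beta(du)=U(X-B).$$
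Hence $E=\div(U(X-B))+2m\Re X$, and
\begin{align*}
\mathcal{L}&=\tfrac1{12}E^{2}-2\langle UX,\partial\beta\rangle+(6-4K)|B|^{2}+\tfrac12m|X+B|^{2}\\
&\qquad+mr\Re(X+B)-3r^{2}.
\end{align*}
Since $\partial(dr)$ is real,
\begin{align*}
\partial(UX)&=\div(U(X-B))+\overline{\partial(\beta\bar{U})}\\
&=E-2m\Re X+U\overline{\partial\beta}-\tfrac12m(1+f\kappa)\bar{B}.
\end{align*}
Using this and Lemma \ref{deriv}, we compute
\begin{align*}
\div_{M}Z_{1}&=\Re\left(2X\partial(UX)+(2m+6)X^{2}\right)\\
&=2E\Re X+12(\Re X)^{2}-(2m+6)|X|^{2}\\
&\qquad+2\langle UX,\partial\beta\rangle-m\Re\left((1+f\kappa)X\bar{B}\right),\\
\div_{M}Z_{2}&=fm\left(|X|^{2}-|B|^{2}\right)+fr\left(E-m\Re(X+B)\right)\\
&\qquad+2fr\Re\left((3+\bar\kappa)(X-B)\right),\\
\div_{M}Z_{3}&=2r\Re\left(\bar\zeta(X+B)\right)+r^{2}\Re\left(D\zeta+\tfrac12(3+f\bar\kappa)\zeta\right).
\end{align*}
Add these to $\mathcal{L}$ and subtract $F^{2}/12$. All terms containing $E$ or $\partial\beta$ cancel. Because $4K=\frac12fm(1+|\kappa|^{2}-\Theta)-m$, the terms quadratic in $(X,B)$ sum to
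$$\tfrac12fm\left(\Theta|B|^{2}-|X+\bar\kappa B|^{2}\right).$$
Because $\zeta-2-3f=f(2\kappa/\gamma-\kappa)$, the terms linear in $(X,B)$ sum to
$$2r\Re\left((\bar\zeta-2-3f)(X+B)+f\bar\kappa(X-B)\right)=4fr\Re\Big(\frac{\bar\kappa}{\bar\gamma}(X+\bar\kappa B)\Big).$$
Now $A=U\left(X+\bar\kappa B-4\kappa r/(m\gamma)\right)$. Completing the square gives \eqref{ident} with
$$C=\Re\left(D\zeta+\tfrac12(3+f\bar\kappa)\zeta\right)-3-3f^{2}+2f(f-1)|\kappa/\gamma|^{2}.$$

\emph{Step 2: $C$ is positive.} We have $D\psi=(2\gamma^{-2}-1)D\kappa$. So Lemma \ref{deriv} gives $C=f^{2}C_{2}+fC_{1}$, where
\begin{align*}
C_{2}&=\Re\left((\gamma^{-2}-\tfrac12)\kappa(3-\bar\kappa)+\psi(\tfrac32+\bar\kappa)\right)-3+2|\kappa/\gamma|^{2},\\
C_{1}&=\Re\left(\bar\kappa-(\gamma^{-2}-\tfrac12)(1+\kappa-\Theta)-\tfrac12\psi\bar\kappa\right)-2|\kappa/\gamma|^{2}.
\end{align*}
Substitute $\kappa=1-\gamma$ and $\gamma=|\gamma|e^{i\theta}$, and put
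$$p=(2\cos\theta-|\gamma|)^{2}=(1-|\kappa|^{2})^{2}/|\gamma|^{2}.$$
Expanding, we find
\begin{align*}
C_{2}&=p\left(|\gamma|^{-2}+\Re\gamma^{-1}-\tfrac12\right),\\
C_{1}&=-p\left(|\gamma|^{-2}-\tfrac12\right)+\Theta\left(\Re\gamma^{-2}-\tfrac12\right).
\end{align*}
By \eqref{bounds}, $C_{2}>0$ and $\Re\gamma^{-2}=2(\Re\gamma^{-1})^{2}-|\gamma|^{-2}\geq\frac12-|\gamma|^{-2}$. Using \eqref{bounds} again,
$$C_{1}+C_{2}\geq\frac{p}{1+|\kappa|}-\frac{(1-|\kappa|)^{2}}{|\gamma|^{2}}\geq0 .$$
Thus $C\geq f(f-1)C_{2}>0$.

\emph{Step 3: integration.} Integrate \eqref{ident} against $dV$ over $\{\rho\geq\epsilon\}$ with a small disc about $o$ removed. The fields $Z_{a}$ are bounded near $o$, so their flux through the small circle vanishes as it shrinks.

Near $\partial\Sigma$ we have $\beta=0$, so $Z_{1}=(dr)^{2}/U$ and $Z_{2}=fr\,dr$ are bounded. Their flux through $\{\rho=\epsilon\}$ is at most a constant times $\epsilon$ times the length of this curve. By the coarea formula, this tends to zero along a sequence $\epsilon\rightarrow0$.

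Finally, the outward normal is $-U/|U|$, and $\langle Z_{3},U\rangle=r^{2}\Re\zeta\geq0$ because $\Re\gamma>0$. So the outward flux of $Z_{3}$ is non-positive. Discarding it and the non-negative term containing $\Theta$, and letting $\epsilon\rightarrow0$, proves the inequality.
\end{proof}

The next result shows that a Lie derivative can make any admissible pair as close to balanced as we wish.

\begin{proposition}\label{dense}
The defects $A(\beta_{\xi},r_{\xi})$, where $\xi$ ranges over the smooth vector fields with compact support in $\Sigma^{*}$, are dense in $L^{2}(f\,dV)$.
\end{proposition}
\begin{proof}
Take a vector field orthogonal to all these defects and multiply it by $\rho f$. The result $Y$ satisfies
$$\int\frac{|Y|^{2}}{\rho f}\,dA<\infty,\qquad \int\langle Y,A(\beta_{\xi},r_{\xi})\rangle\,dA=0\quad\text{for all }\xi .$$
We must show that $Y=0$. Put $\eta=Y/U$. As $\beta_{\xi}=\frac12\db\xi$ and $r_{\xi}=\langle\xi,U\rangle$, the second condition says that
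$$\tfrac12\partial(\gamma UY)=U\left(\Re\partial Y+4\Re(\bar\eta\kappa/\gamma)\right)$$
in the sense of distributions. By Lemma \ref{deriv}, this is
$$\kappa\,\partial Y+\overline{\partial Y}=R,\qquad\text{where}\quad R=-\Omega\eta-8\Re(\bar\eta\kappa/\gamma).$$
Hence $(1-|\kappa|^{2})\partial Y=\bar{R}-\bar\kappa R$. This equation is elliptic, so $Y$ is smooth on $\Sigma^{*}$. Multiplying by $\eta$ gives
$$(1-|\kappa|^{2})\Re(\eta\,\partial Y)=-\Omega\left(|\eta|^{2}-\Re(\bar\kappa\eta^{2})\right)-8\Re(\bar\eta\kappa/\gamma)\Re(\bar\gamma\eta).$$
The identity $1+\kappa\bar\gamma/\gamma=(1-|\kappa|^{2})/\gamma$ implies
$$2\Re(\bar\eta\kappa/\gamma)\Re(\bar\gamma\eta)=(1-|\kappa|^{2})|\eta|^{2}\Re\gamma^{-1}-\left(|\eta|^{2}-\Re(\bar\kappa\eta^{2})\right).$$
Since $\Omega-4\geq2(1-|\kappa|^{2})$ and $\Re\gamma^{-1}>\frac12$, it follows that
$$\Re(\eta\,\partial Y)\leq-4|\eta|^{2}+2\Re(\bar\kappa\eta^{2}).$$

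Let $\varphi=\rho^{-1}f^{-2}$, so that $mD\log\varphi=-m-4(3+\bar\kappa)$. Then
\begin{align*}
\div(\varphi U\eta^{2})&=\varphi\Re\left(2\eta\,\partial Y+(m+6+mD\log\varphi)\eta^{2}\right)\\
&\leq\varphi\left(-8|\eta|^{2}-6\Re\eta^{2}\right)\leq-2\varphi|\eta|^{2}.
\end{align*}
The function $\log m$ is proper on $\Sigma^{*}$, and $|d\log m|\leq2f|U|$ by Lemma \ref{deriv}. Choose a non-negative $\chi\in C_{c}^{\infty}(\mathbb{R})$ equal to one near zero, and set $\chi_{l}=\chi(l^{-1}\log m)$. Integration by parts gives
$$2\int\chi_{l}\varphi|\eta|^{2}dA\leq\int|d\chi_{l}|\,\varphi|U||\eta|^{2}dA\leq\frac{2\sup|\chi'|}{l}\int\frac{|Y|^{2}}{\rho f}\,dA .$$
Letting $l\rightarrow\infty$ shows that $Y=0$.
\end{proof}

\begin{cor}\label{sup}
Let $\beta$ be smooth and compactly supported in $\Sigma^{\circ}$, and let $r\in H^{1}(M)$ be invariant. Then
$$\sup_{n\in\cN_{c}}I(rg+2\beta+n)\geq0 .$$
\end{cor}
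\begin{proof}
Suppose that the supremum is negative. By Lemma \ref{second} and continuity in $H^{1}$,
$$I(rg+2\beta+2\sigma g_{\Sigma})=I(rg+2\beta)-\int\left(2(E+6r)\sigma+12\sigma^{2}\right)dV$$
for all $\sigma\in C_{c}^{\infty}(\Sigma^{\circ})$, where $E$ is a distribution. This is bounded above, so $E\in L^{2}(dV)$. Lemma \ref{reg} gives $r\in H^{2}(M)$. In particular $r$ is continuous on $\Sigma^{\circ}$, and since $g\in\cN_{c}$ we may assume that $r(o)=0$.

Let $S(\beta,r)$ be the supremum of $I(rg+2\sigma g_{\Sigma}+2\beta+G\tau)$ over compactly supported $\sigma$ and $\tau$. It is negative by assumption. By Lemma \ref{second},
$$S(\beta,r)=\cJ(\beta,r)+\tfrac14\|\ell\|^{2},$$
where $\|\ell\|$ is the norm dual to $\|d\tau\|_{L^{2}}$. So $S$ is continuous under $H^{2}$-small changes of $r$ supported in a fixed small disc about $o$.

Such a change makes the pair admissible. First mollify $r$ near $o$ and correct its value at $o$. Then subtract its linear Taylor polynomial multiplied by a logarithmic cut-off function; in two dimensions this product can be made arbitrarily small in $H^{2}$. We may therefore assume that $(\beta,r)$ is admissible and $S(\beta,r)<0$.

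Let $\xi$ have compact support in $\Sigma^{*}$. Since $I(L_{\xi}g,\cdot)=0$, Proposition \ref{mainprop} gives
\begin{align*}
S(\beta,r)=S(\beta+\beta_{\xi},r+r_{\xi})&\geq\cJ(\beta+\beta_{\xi},r+r_{\xi})\\
&\geq-\frac12\int f\,|A(\beta,r)+A(\beta_{\xi},r_{\xi})|^{2}dV .
\end{align*}
Proposition \ref{dense} now implies that $S(\beta,r)\geq0$, a contradiction.
\end{proof}

\section{The proofs of Theorems \ref{thmA} and \ref{thmB}}\label{sec:5}
Let $\cU'$ be the span of the $T$-invariant TT tensors with $\Delta_{L}h=-\mu h$ and $\mu\leq6$. It is finite-dimensional, it contains $\cU$, and $I\geq0$ on it.

\begin{lemma}\label{upper}
We have $\cU'\subset\cH$, and $\Pi$ is injective on $\cU'$.
\end{lemma}
\begin{proof}
The involution $\iota$ preserves $\cU'$. Odd elements of $\cU'$ vanish by Lemmas \ref{neg} and \ref{local}, so $\cU'\subset\cH$.

Suppose that $h\in\cU'$ and $\Pi(h)=0$. By Lemma \ref{moduli}, there are a smooth field $\xi$ and a function $c$ of mean zero such that $n=h-L_{\xi}g-cg$ lies in $\cN$. Then
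$$0\geq I(n)=I(h)+I(cg).$$
Both terms on the right are non-negative, so $c=0$ and $I(n)=0$. By Lemma \ref{neg}, $h$ is locally a Lie derivative, and Lemma \ref{local} gives $h=0$.
\end{proof}

\begin{lemma}\label{lower}
We have $\dim\cU'\geq k-3$.
\end{lemma}
\begin{proof}
Suppose that $\dim\cU'<k-3$. On the TT tensors in $\cH$ orthogonal to $\cU'$, the form $-I$ controls the square of the $H^{1}$-norm. By Lemma \ref{moduli}, there is an $\epsilon>0$ such that $I+\epsilon|\Pi|^{2}\leq0$ on these tensors. For $h\in\cH$, let $c_{h}g$ be its conformal component of mean zero, and define
$$\tilde{I}(h)=I(h-c_{h}g)+\epsilon|\Pi(h)|^{2}.$$
Since $I(g)<0$, this quadratic form is non-positive on a subspace of $\cH$ of codimension $\dim\cU'$. On $\cN_{c}$ we have $\tilde{I}\leq I$, and both forms are negative definite there by Lemma \ref{neg}.

Choose a space $\mathcal{K}$ of compactly supported tensors $2\beta$ that $\Pi$ maps isomorphically onto $\cQ$. Choose increasing finite-dimensional subspaces $\cN_{l}\subset\cN_{c}$ whose union is $H^{1}$-dense in $\cN_{c}$. The $\tilde{I}$-orthogonal complement of $\cN_{l}$ in $\mathcal{K}\oplus\cN_{l}$ is a graph over $\mathcal{K}$, so it has dimension $k-3$. It therefore contains an element $h_{l}=2\beta_{l}+n_{l}$ with $|\Pi(h_{l})|=1$ and $\tilde{I}(h_{l})\leq0$.

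Put $r_{l}=-c_{h_{l}}$. Then $I(h_{l}+r_{l}g)\leq-\epsilon$, and $I(h_{l}+r_{l}g,n)=\tilde{I}(h_{l},n)=0$ for all $n\in\cN_{l}$. As $I\leq0$ on $\cN_{l}$, we conclude that
\begin{equation}\label{minimax}
I(r_{l}g+2\beta_{l}+n)\leq-\epsilon\qquad\text{for all }n\in\cN_{l}.
\end{equation}
The tensors $2\beta_{l}$ are bounded in $\mathcal{K}$. Taking $n=0$ and using the Lichnerowicz--Obata bound, we see that $r_{l}$ is bounded in $H^{1}(M)$. Pass to a subsequence along which $\beta_{l}\rightarrow\beta$ and $r_{l}\rightharpoonup r$ weakly. By \eqref{Istd}, the left-hand side of \eqref{minimax} is lower semicontinuous under this convergence. So $I(rg+2\beta+n)\leq-\epsilon$ for all $n$ in the union of the $\cN_{l}$, and by density for all $n\in\cN_{c}$. This contradicts Corollary \ref{sup}.
\end{proof}

It remains to see that the directions we have found are strictly destabilising. For the classical toric metrics, the next lemma is contained in \cite{LS}.

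\begin{lemma}\label{strict}
We have $\cU'=\cU$.
\end{lemma}
\begin{proof}
Let $h\in\cH$ be TT with $\Delta_{L}h=-6h$, so that $I(h,\cdot)=0$. We must show that $h=0$.

By Lemma \ref{moduli}, adding a Lie derivative to $h$ makes its component $\beta$ compactly supported. As $\nabla^{2}u$ is invertible at $o$, a further compactly supported Lie derivative arranges that $dr(o)=0$. Proposition \ref{dense} then gives smooth fields $\xi_{l}$ and a constant $r_{*}$ such that $h+L_{\xi_{l}}g$ has components $\beta_{l}$ and $r_{l}+r_{*}$, where $(\beta_{l},r_{l})$ is admissible and its defect $A_{l}$ tends to zero in $L^{2}(f\,dV)$.

Choose $\sigma_{l}\in C_{c}^{\infty}(\Sigma^{\circ})$ with $\sigma_{l}+r_{l}/2+E_{l}/12\rightarrow0$ in $L^{2}(dV)$, and put
$$h_{l}=r_{l}g+2\sigma_{l}g_{\Sigma}+2\beta_{l},\qquad n_{l}=h+L_{\xi_{l}}g-h_{l}\in\cN .$$
By Lemma \ref{second} and Proposition \ref{mainprop},
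$$0\geq I(n_{l})=I(h_{l})\geq\int\Big(\frac1{12}F_{l}^{2}+Cr_{l}^{2}\Big)dV-o(1).$$
So $I(n_{l})\rightarrow0$, and $F_{l}$ and $r_{l}$ tend to zero in $L^{2}_{\mathrm{loc}}(\Sigma^{*})$. Since $A_{l}\rightarrow0$ and $\gamma U\neq0$, the tensors $\beta_{l}$ tend to zero as distributions on $\Sigma^{*}$. Hence so do $E_{l}$, $\sigma_{l}$ and $h_{l}$.

We claim that $\xi_{l}$ converges on some disc. With $\varsigma=\sigma+r/2$, the first variations of $\rho^{-1}\Delta\rho$ and $m$ in the direction \eqref{comp} are $E+12\varsigma$ and $2m(\Re X-\varsigma)$. For $L_{\xi}g$ these equal $0$ and $\xi(m)$. Therefore
$$F(\beta_{\xi},r_{\xi})=6\xi(m)/m+6f\xi(u),\qquad r_{\xi}=\xi(u).$$
It follows that $\xi_{l}(u)$ and $\xi_{l}(m)$ converge in $L^{2}_{\mathrm{loc}}(\Sigma^{*})$. On a small disc where $du\wedge dm\neq0$, the fields $\xi_{l}$ thus converge in $L^{2}$ to a field $\xi$.

Over this disc, $n_{l}\rightarrow h+L_{\xi}g$ as distributions. Since $I(n_{l})\rightarrow0$, Lemma \ref{neg} shows that the limit is $G\tau$ with $\tau$ constant. In particular $L_{\xi}g$ is smooth, so $\xi$ is smooth, and $h$ is a Lie derivative on an open subset of $M$. Lemma \ref{local} gives $h=0$.
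\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We have $\dim\cQ=k-3=b_{2}(M)-1$. By Lemmas \ref{upper} and \ref{lower}, the map $\Pi:\cU'\rightarrow\cQ$ is an isomorphism. By Lemma \ref{strict}, $\cU'=\cU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Myers's theorem, $M=\widetilde{M}/\Gamma$ with $\widetilde{M}$ closed and simply connected and $\Gamma$ finite. The lifted Killing fields generate an effective action of a two-torus $T$ on $\widetilde{M}$ that commutes with $\Gamma$. Let $k=\chi(\widetilde{M})$.

If $k\leq3$, then $\widetilde{M}$ is the standard $\mathbb{S}^{4}$ or $\mathbb{CP}^{2}$ by Theorem \ref{LSthm}. The only non-trivial free isometric quotient of these is $\mathbb{RP}^{4}$.

Let $k\geq4$. The isomorphism $\Pi:\cU\rightarrow\cQ$ is $\Gamma$-equivariant, and $\Gamma$-invariant elements of $\cU$ descend to $M$. So it is enough to show that $\cQ^{\Gamma}\neq0$. The group $\Gamma$ acts isometrically on $\Sigma$ and fixes $o$. It acts freely on the vertices, as these are points of $\widetilde{M}$. Uniformising $\Sigma$ with $o$ at the origin makes $\Gamma$ a subgroup of $O(2)$, and \eqref{res} gives
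$$\dim\cQ^{\Gamma}=k/|\Gamma|-\dim\mathfrak{m}^{\Gamma}.$$
There are four cases.
\begin{itemize}
\item If $\Gamma$ is trivial, the dimension is $k-3\geq1$.
\item If $\Gamma$ is generated by one reflection, it is $k/2-1\geq1$.
\item If $\Gamma$ contains a reflection and a non-trivial rotation, it is $k/|\Gamma|\geq1$.
\item If $\Gamma$ is a non-trivial group of rotations, it is $k/|\Gamma|-1$. Were this zero, some element of $\Gamma$ would carry an edge to an adjacent edge. That is impossible, because $\Gamma$ preserves isotropy groups.
\end{itemize}
So $\cU^{\Gamma}\neq0$. This space is preserved by $\Delta_{L}$, so it contains an eigentensor, which descends to a solution of \eqref{unstable} on $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Kr\"oncke \cite{Kr} proved that linearly unstable Einstein metrics are dynamically unstable, and that so is the Fubini--Study metric on $\mathbb{CP}^{2}$. Four-dimensional spherical space forms are dynamically stable by Hamilton's theorem on positive curvature operator \cite{Ham}. The claim follows from Theorem \ref{thmA}.
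\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Take a TT tensor $h$ with $I(h)>0$. As $g$ is not a round sphere, $h$ is the velocity of a path $g_{s}$ of constant scalar curvature metrics of fixed volume \cite[Theorem 4.44]{Bes}. Then $\scal(g_{s})>\scal(g)$ for small $s\neq0$. By \cite[Theorem C]{BWZ}, constant scalar curvature metrics sufficiently close to $g$ are Yamabe minimisers. Hence the Yamabe constant of $[g_{s}]$ exceeds that of $[g]$.
\end{proof}

\end{document}
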